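\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Estimating the unseen in metric spaces:\\ a Good-Turing theorem for the Wasserstein distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Wasserstein distance between an unknown distribution and the empirical measure of an iid sample can be estimated from that sample, with an error which tends to zero uniformly over all distributions on all metric spaces of diameter one. The same is true of the distance which would be reached with any fixed multiple of the sample size, and of the future missing mass, once a small fraction of the sample may be discounted. As a consequence the transport cost between distributions on $k$ points can be estimated to fixed accuracy from $o(k)$ observations, for every bounded cost function. These results follow from a theorem on graphs: without any restriction on the degrees, the weight of a maximum fractional matching is determined, up to a small multiple of the number of vertices, by the subgraph induced on a vanishing random fraction of the vertices. The guaranteed convergence is very slow, and no polynomial rate is possible.
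\end{abstract}

\section{Introduction}

How far is a collection of images from the distribution which produced it? How much closer would it be, if we paid for ten times as many? Can this be decided by looking only at the images we have? For an iid sample $X_1,\dots,X_n$ from a probability measure $\mu$ on a metric space $(\mathcal X,d)$, with empirical measure $\hat\mu_n$, these are questions about $W(\hat\mu_n,\mu)$ and $W(\hat\mu_{10n},\mu)$. Here
\[
W(\mu,\nu)=\inf\Big\{\int d(x,y)\,\pi(dx,dy):\pi\text{ is a coupling of }\mu\text{ and }\nu\Big\}
\]
is the \emph{Wasserstein distance}. In low dimensions $W(\hat\mu_n,\mu)$ is known to be small \cite{Dudley,WB}. In high dimensions it can stay comparable to the diameter for every realistic $n$, and its value has to be inferred from the data.

For the discrete metric, where $W$ is the total variation distance, such questions belong to a classical theory. The Good-Turing formula \cite{Good} estimates the mass of the unseen species. Good and Toulmin \cite{GT} and Efron and Thisted \cite{ET} extrapolate to larger samples, which is possible up to a size of order $n\ln n$ \cite{OSW,VV16}. The distance between two distributions on $k$ species can be estimated from order $k/\ln k$ observations, too few to learn either of them \cite{VV11,JHW}. All these results use the fact that the target is a sum of separate contributions of the species.

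Maurer \cite{Maurer} studied the extension of this theory to metric spaces, where there is no such decomposition. The mass at distance more than $r$ from the sample can still be estimated in any dimension, by an argument due to Chatterjee which is developed further in \cite{CDH}. But its expectation cannot be estimated \cite[Proposition 2.6]{Maurer}, because one rare point may be close to everything else. The same example rules out extrapolation. Maurer also gave an empirical upper bound on $W(\hat\mu_n,\mu)$ \cite[Theorem 3.1]{Maurer}, which is informative when the sample has a small net.

Other empirical bounds come from symmetrization. For an independent copy $\hat\mu_n'$ of $\hat\mu_n$ one has $\E W(\hat\mu_n,\mu)\le\E W(\hat\mu_n,\hat\mu_n')\le2\E W(\hat\mu_n,\mu)$, and \cite{CKW} gives bounds of this quality for the discrete metric. They determine the distance only up to a constant factor. For the distance between two distributions, the estimators analyzed in \cite{DNNR,NWR,HSM} need at least as many observations as it takes to learn one of them. Niles-Weed and Rigollet \cite{NWR} ask if the gain in sample size known from the discrete case has a counterpart for $W$. Their question concerns vanishing errors in a fixed dimension. We consider the complementary regime of a fixed error in arbitrary spaces, for which we know of no earlier positive result.

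We find that the unseen can be estimated in every metric space, if it is measured by transport. A single function of the observed distances estimates $W(\hat\mu_n,\mu)$ with vanishing error, with no assumption on dimension, covering numbers or the distribution. Another one predicts $W(\hat\mu_{Ln},\mu)$, for any fixed $L$. A similar result for the missing mass shows that a small number of exceptional sample points is the only obstacle to its extrapolation. We do not determine the optimal rate. For $W(\hat\mu_n,\mu)$ our upper bound is of order $(\log^*n)^{-1/9}$ and our lower bound of order $1/\ln n$.

The results are stated in Section \ref{sec:results}, some applications are given in Section \ref{sec:appl}, and Section \ref{sec:proofs} has the proofs.

\subsection{Notation and conventions}

We write $[m]=\{1,\dots,m\}$ and $t_+=\max\{t,0\}$. The letters $c$ and $C$ denote positive absolute constants, which may change between occurrences. The $j$-fold iterate of the exponential function is $\exp^{(j)}$, and $\log^*n$ is the least $j$ with $\exp^{(j)}(1)\ge n$. For $\epsilon\in(0,1)$ and $L\ge1$ let
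\[
n_0(\epsilon,L)=\exp^{(j)}(L)\quad\text{with } j=\lceil C\epsilon^{-9}\rceil .
\]
Statements involving $n_0$ hold as soon as $C$ is large enough. Replacing $\epsilon$ by a constant multiple, or $L$ by $CL\epsilon^{-C}$, can be absorbed in this constant.

The space $\mathcal X$ is Polish, $\mu$ and $\nu$ are Borel probability measures, and $d:\mathcal X\times\mathcal X\to[0,1]$ is any measurable function. Neither symmetry nor the triangle inequality is needed, unless we say that $d$ is a metric. The variables $X_1,X_2,\dots\sim\mu$ and $Y_1,Y_2,\dots\sim\nu$ are independent, and $\hat\mu_m$ and $\hat\nu_m$ are the empirical measures of the first $m$ of them. Only $\X=(X_1,\dots,X_n)$ and $\Y=(Y_1,\dots,Y_n)$ are observed. We write $d(\X,\Y)$ for the matrix $(d(X_i,Y_j))_{i,j\in[n]}$, and $B(x,r)=\{y:d(x,y)\le r\}$.

\section{Results}\label{sec:results}

We begin with the Wasserstein distance and the missing mass. Then we state the theorem on graphs from which both results are derived, and finally two limitations.

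\subsection{The distance to the empirical measure}

\begin{theorem}\label{thm:main}
(Proof in Section \ref{sec:iid}) Let $\epsilon\in(0,1)$, $L\ge1$, $n\ge n_0(\epsilon,L)$ and $n\le m\le Ln$. There are functions $F_1$ and $F_2$ on $n\times n$ matrices, depending only on $n$, $m$ and $\epsilon$, such that for all $\mathcal X$, $d$, $\mu$ and $\nu$

(i) $\E\,|F_1(d(\X,\X))-W(\hat\mu_m,\mu)|\le\epsilon$,

(ii) $\E\,|F_2(d(\X,\Y))-W(\hat\mu_m,\nu)|\le\epsilon$.

\noindent Both bounds also hold if the distances are replaced by their expectations.
\end{theorem}

Taking $L=1$ and solving for $\epsilon$ gives the following.

\begin{corollary}\label{cor:gt}
For every $n\ge2$ there is a function $F$ such that
\[
\sup_{\mathcal X,d,\mu}\E\,|F(d(\X,\X))-W(\hat\mu_n,\mu)|\le C(\log^*n)^{-1/9}.
\]
\end{corollary}

\noindent Remarks:

1. \textbf{What the estimator knows.} It sees only the distances between the observed points and needs no description of the space. For a metric $d$ of diameter one, the theorem applied to $d^p$ gives corresponding statements for the $p$-Wasserstein distance. An unbounded metric can be truncated.

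2. \textbf{The horizon.} For fixed $\epsilon$ the ratio $m/n$ may tend to infinity like an iterated logarithm of $n$. For small $\epsilon$ no estimator can achieve more than order $\ln n$ in (ii). This follows from the argument of Section \ref{sec:sublinear}, because order $k/\ln k$ observations are necessary to estimate the total variation distance on $k$ points \cite{VV11,JHW}.

3. \textbf{Practical use.} The estimators are explicit, but the size of $n_0$ makes the theorem a statement about what is possible in principle.

\subsection{The future missing mass}

Fix $r\ge0$. For $I\subseteq[m]$ let
\[
\hat M_m^{\setminus I}=\mu\Big(\bigcap_{i\in[m]\setminus I}B(X_i,r)^c\Big).
\]
Thus $\hat M_m=\hat M_m^{\setminus\emptyset}$ is the conditional missing mass of \cite{Maurer} for a sample of size $m$. For $\kappa\in\mathbb N$ define
\[
\hat M_{m,\kappa}=\max_{I\subseteq[m]}\Big(\hat M_m^{\setminus I}-\frac{\kappa|I|}{m}\Big),
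\quad\text{so that}\quad
\hat M_m\le\hat M_{m,\kappa}\le\max_{|I|\le m/\kappa}\hat M_m^{\setminus I}.
\]
By the max-flow min-cut theorem $\hat M_{m,\kappa}$ is the mass which remains uncovered, if each ball may account for a mass of at most $\kappa/m$.

\begin{theorem}\label{thm:mm}
(Proof in Section \ref{sec:iid}) Let $n\ge n_0(\epsilon/\kappa,L)$ and $n\le m\le Ln$. There is a function $F$, depending only on $n,m,\epsilon,\kappa$ and $r$, such that for all $\mathcal X$, $d$ and $\mu$
\[
\E\,|F(d(\X,\X))-\hat M_{m,\kappa}|\le\epsilon
\quad\text{and}\quad
\E\,|F(d(\X,\X))-\E\hat M_{m,\kappa}|\le\epsilon .
\]
\end{theorem}

So the expected and the future missing mass can be estimated, except when they are changed substantially by the deletion of a small fraction of the sample. This is what happens in the counterexample of \cite{Maurer}. For the discrete metric and $r<1$ we have $\hat M_{m,\kappa}=\sum_x(\mu\{x\}-\kappa\hat\mu_m\{x\})_+$, and Chernoff's bound gives $\E[\hat M_{m,\kappa}-\hat M_m]\le e^{-\kappa/8}$ for $\kappa\ge2$. In this case we recover the classical problem of extrapolation.

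\subsection{Matchings and random induced subgraphs}

Let $V=[N]$, and let $w$ assign a weight $w(u,v)\in[0,1]$ to every unordered pair of distinct vertices. Define
\[
\Gamma(w)=\min\Big\{\frac1N\sum_{v\in V}f(v):f\in[0,1]^V,\ f(u)+f(v)\ge w(u,v)\text{ for all }u\ne v\Big\}.
\]
By linear programming duality $N\Gamma(w)$ is the maximal weight of a fractional matching. If the pairs of positive weight form a bipartite graph, it is the maximal weight of a matching (Egerv\'ary's theorem, see \cite{Schrijver}). We write $w|_R$ for the restriction of $w$ to the pairs contained in $R\subseteq V$.

\begin{theorem}\label{thm:graph}
(Proof in Sections \ref{sec:covers} to \ref{sec:graphproof}) Let $\epsilon,\delta\in(0,1)$ and $N\ge n_0(\epsilon,1/\delta)$, and let $R$ contain each vertex independently with probability $\delta$. There is a function $F$, depending only on $N$, $\epsilon$ and $\delta$, such that for every $w$
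\[
\E\,|F(R,w|_R)-\Gamma(w)|\le\epsilon .
\]
\end{theorem}

\noindent Remarks:

1. \textbf{Rescaling is not enough.} Sampling multiplies the matching number of a complete bipartite graph by about $\delta$, and that of a union of disjoint edges by about $\delta^2$. A general graph has parts of all densities, which compete for the same vertices.

2. \textbf{Earlier work.} For bounded degrees the matching number is approximated by local statistics \cite{NO}, and such statistics can be recovered from a vertex sample \cite{KW}. For unbounded degrees, no algorithm of bounded radius finds even a constant-factor approximation \cite{KMW}. The matching number of an arbitrary graph can be estimated up to a constant factor from about as many random edges as the graph has \cite{KMNT}, and up to $\epsilon N$ from $N^{2-c(\epsilon)}$ adaptive queries to the adjacency matrix \cite{BKS}. These procedures have access to all vertices. In our problem most vertices are never seen.

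3. \textbf{Method.} We build a sparse subgraph with almost the same value as $w$, such that membership of a pair can be decided from its weights to the sample. The optimal $f$ for a sparse graph cannot be computed from the sample, but it has a nearly unbiased estimate with very large variance. Averaging over many neighbors removes this variance, and that is enough to find the constraints which should be added to the graph. Where there are too few neighbors, all the constraints can be added. The repeated addition of violated constraints is familiar from matching algorithms \cite{AG,BKS}, and our way of narrowing them down resembles the container method of \cite{KleW}.

\subsection{Two negative results}

The conditional missing mass can be estimated at the rate $n^{-1/2}$ \cite{Maurer}. Nothing similar holds for $W(\hat\mu_n,\mu)$. Also, for a metric $d$ this distance is the supremum of the empirical process over the $1$-Lipschitz functions, and one might suspect that Corollary \ref{cor:gt} is a general fact about such suprema. It is not.

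\begin{proposition}\label{prop:neg}
(Proof in Section \ref{sec:neg})

(i) Let $n$ be large and even, and let $d$ be the discrete metric on $[n]$. For every $F$ there is $\mu$ with $\E|F(\X)-W(\hat\mu_n,\mu)|\ge c/\ln n$.

(ii) For all $n$ and $\epsilon\in(0,1)$ there are a finite set $\mathcal X$ and a class $\mathcal F$ of functions $\mathcal X\to[-1,1]$, such that for every $F$ there is $\mu$ with
\[
\E\,\Big|F(\X)-\sup_{f\in\mathcal F}\big|{\textstyle\int} f\,d\mu-{\textstyle\int} f\,d\hat\mu_n\big|\Big|\ge\frac12-\epsilon .
\]
\end{proposition}

\section{Applications}\label{sec:appl}

\subsection{Confidence balls and Lipschitz losses}

Let $d$ be a metric, let $\epsilon_n$ be the bound in Corollary \ref{cor:gt}, and put $\hat r=F(d(\X,\X))+\sqrt{\epsilon_n}$. By Markov's inequality, with probability at least $1-\sqrt{\epsilon_n}$,
\[
W(\hat\mu_n,\mu)\le\hat r\le W(\hat\mu_n,\mu)+2\sqrt{\epsilon_n}.
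\]
So the Wasserstein ball of radius $\hat r$ about $\hat\mu_n$ contains $\mu$, and its radius exceeds the smallest possible one by a vanishing amount. Such balls are used in distributionally robust optimization \cite{EK}. Equivalently $\hat r$ bounds the generalization gap of all $1$-Lipschitz losses, and one of them nearly attains the bound. Theorem \ref{thm:main} predicts how much the bound will improve if more data are collected.

\subsection{Distances from a sublinear sample}\label{sec:sublinear}

It takes order $k$ observations to learn a distribution on $k$ well separated points. Transport costs can be estimated from fewer.

\begin{corollary}
For $\epsilon,\delta\in(0,1)$ and all sufficiently large $k$ there is a function $F$ such that, with $n=\lceil\delta k\rceil$,
\[
\E\,|F(d(\X,\Y))-W(\mu,\nu)|\le3\epsilon
\]
for every $d$, every $\nu$ and every $\mu$ supported on at most $k$ points. If $d$ is a metric, it suffices that $\mu$ is carried by $k$ measurable sets of diameter at most $\epsilon$.
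\end{corollary}

\begin{proof}
Use Theorem \ref{thm:main} (ii) with $m=\lceil k/\epsilon^2\rceil$ and $L=2/(\delta\epsilon^2)$. In the first case $|W(\hat\mu_m,\nu)-W(\mu,\nu)|$ is at most the total variation distance of $\hat\mu_m$ and $\mu$, whose expectation is at most $\frac12\sqrt{k/m}\le\epsilon/2$. In the second case it is at most $W(\hat\mu_m,\mu)$. Making the sets disjoint and coupling within them as far as possible gives $\E W(\hat\mu_m,\mu)\le\epsilon+\epsilon/2$.
\end{proof}

\subsection{Anomaly detection}

Consider the rule which flags every point at distance more than $r$ from a reference sample. Its rate of false alarms is the conditional missing mass \cite[Section 3.1]{Maurer}. Theorem \ref{thm:mm} lets a pilot study bound this rate for a reference sample which is $L$ times larger. Up to the estimation error the bound is valid, and it is no larger than the worst rate which could result from the loss of a fraction $1/\kappa$ of the reference points.

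\section{Proofs}\label{sec:proofs}

Sections \ref{sec:covers} to \ref{sec:graphproof} prove Theorem \ref{thm:graph}. In these sections $w$ is fixed, $\Gamma=\Gamma(w)$, the number $1/\epsilon\ge2$ is an integer, and $p\in(0,\epsilon]$ is a parameter to be chosen at the end.

\subsection{Covers, probes and sparse graphs}\label{sec:covers}

For functions on $V$ we use $\ip fg=N^{-1}\sum_vf(v)g(v)$ and the correspondingly normalized norms $\|\cdot\|_1\le\|\cdot\|_2$. Matrices act without normalization, $(Af)(v)=\sum_uA(v,u)f(u)$. A graph is a set of pairs from $V$, and $H[U]$ consists of the edges of $H$ contained in $U$.

A function $f\in[0,1]^V$ \emph{covers} $H$ if $f(u)+f(v)\ge w(u,v)$ for all $uv\in H$. Let $f_H$ be the unique minimizer of
\[
\phi(f)=\ip f1+\epsilon\|f\|_2^2
\]
among the covers of $H$. The covers form a convex set, so
\begin{equation}\label{eq:convex}
\phi(f)\ge\phi(f_H)+\epsilon\|f-f_H\|_2^2\quad\text{whenever $f$ covers $H$.}
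\end{equation}
Comparison with the constant $1/2$ and with the minimizer defining $\Gamma$ gives
\begin{equation}\label{eq:upper}
\ip{f_H}1\le\phi(f_H)\le\min\{1,\Gamma+\epsilon\}.
\end{equation}

A \emph{probe} is a random set containing the vertices independently with a common probability, which is at most $p$. Our construction uses a fixed number of independent probes and some further random numbers, all generated without reference to $w$. Let $R$ be the union of all the probes. A random function on $V$ is \emph{visible} if its value at $v$ is computed, by a rule not depending on $w$, from these random inputs and $w|_{R\cup\{v\}}$. A random graph or matrix is visible if its entry at $uv$ is computed in the same way from $w|_{R\cup\{u,v\}}$. If $A$ and $g$ are visible and $R'$ is a probe, then $v\mapsto\sum_{u\in R'}A(v,u)g(u)$ is visible. The function $f_H$ is in general not visible, even if $H$ is. Whenever a step uses new random inputs, they are independent of all earlier ones, to which we refer as the \emph{past}.

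For $\Delta\ge1$ a random graph $H$ is \emph{$\Delta$-sparse} if
\[
\E\,\frac1N\sum_v\deg_H(v)^j\le(j\Delta)^j\quad\text{for all }j\in\mathbb N.
\]
By Minkowski's inequality the union of a $\Delta$-sparse and a $\Delta'$-sparse graph is $(\Delta+\Delta')$-sparse.

We need a bound on the size of the set $B_H(v,j)$ of vertices within graph distance $j$ of $v$. The number of walks of length $j$ in a fixed graph is $\sum_v\deg(v)\,\E_v\prod_{i=1}^{j-1}\deg(Z_i)$, where $(Z_i)$ is the simple random walk started at $v$. The measure $\deg$ is stationary, so by H\"older's inequality this number is at most $\sum_v\deg(v)^j$. For $\Delta$-sparse $H$ it follows that
\begin{equation}\label{eq:balls}
\E\,\frac1N\sum_v|B_H(v,j)|\le(j+1)(j\Delta)^j .
\end{equation}

\subsection{Extrapolation}

A decision tree computes a function of a set $U\subseteq V$ by asking successively whether certain vertices belong to $U$, never repeating a question. The following lemma takes the place of the Good-Toulmin formula. It restricts only the number of positive answers, not the depth of the tree. Bounded analytic functions have been used for related problems of recovery in \cite{PSW}. Let $R_q$ contain each vertex independently with probability $q$.

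\begin{lemma}\label{lem:extra}
Let $Q\in\mathbb N$, $\eta\in(0,1)$, $\beta=p/4$ and $l=\lceil\beta^{-1}(Q\ln(2/\beta)+\ln(1/\eta))\rceil$. There are $p_1,\dots,p_l\in(0,p]$ and real $\alpha_1,\dots,\alpha_l$ with $\sum_i|\alpha_i|\le(l/\beta)^l$, such that
\[
\Big|\Theta(V)-\sum_{i=1}^l\alpha_i\,\E\,\Theta(R_{p_i})\Big|\le\eta
\]
for every $\Theta:2^V\to[0,1]$ computed by a decision tree with at most $Q$ positive answers on each branch.
\end{lemma}

\begin{proof}
Suppose that the leaf $\omega$ has output $\Theta_\omega$ and is reached by $a_\omega$ positive and $b_\omega$ negative answers. The polynomial $\Pi(z)=\sum_\omega\Theta_\omega z^{a_\omega}(1-z)^{b_\omega}$ satisfies $\Pi(q)=\E\Theta(R_q)$ and $\Pi(1)=\Theta(V)$. For complex $z$ with $|1-z|\le1-\beta$ we have $|z|\le2$, so
\[
|\Pi(z)|\le(2/\beta)^Q\sum_\omega\beta^{a_\omega}(1-\beta)^{b_\omega}=(2/\beta)^Q .
\]
Hence $\tilde\Pi(x)=\Pi(1-(1-\beta)x)$ is bounded by $(2/\beta)^Q$ on the closed unit disc.

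Let $x_i=1-\beta-i\beta/l$ and $p_i=1-(1-\beta)x_i\in(0,3\beta]$ for $i\in[l]$. Define
\[
\mathcal B(x)=\prod_{i=1}^l\frac{x-x_i}{1-x_ix}\quad\text{and}\quad\alpha_i=-\frac{\mathcal B(0)}{x_i\mathcal B'(x_i)} .
\]
The sum of the residues of $\mathcal B(0)\tilde\Pi(x)/(x\mathcal B(x))$ in the unit disc is $\Pi(1)-\sum_i\alpha_i\Pi(p_i)$. Since $|\mathcal B|=1$ on the unit circle, its modulus is at most $|\mathcal B(0)|(2/\beta)^Q\le e^{-\beta l}(2/\beta)^Q\le\eta$. Finally $|\mathcal B(0)|\le x_i$ and $|\mathcal B'(x_i)|\ge\prod_{j\ne i}|x_i-x_j|\ge(\beta/l)^{l-1}$, which gives the bound on the coefficients.
\end{proof}

\subsection{Estimation on sparse graphs}

We first approximate $f_H$ by a rule to which Lemma \ref{lem:extra} applies.

\begin{lemma}\label{lem:local}
For $\Delta\ge1$ there are integers $D,k\le(\Delta/\epsilon)^C$ and a rule which assigns to every graph $H$ a function $g_H\in[0,1]^V$, using only the weights on the edges of $H$, with these properties.

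(i) If $H$ is $\Delta$-sparse, then $\E\|g_H-f_H\|_1\le\epsilon^4/2$.

(ii) For every $H$ and $v$, the function $U\mapsto g_{H[U\cup\{v\}]}(v)$ is computed by a decision tree which asks only about vertices in $B_H(v,k+1)$ and has at most $(D+1)^{k+1}$ positive answers on each branch.
\end{lemma}

\begin{proof}
Obtain $H^\circ$ from $H$ by deleting all edges at vertices of degree more than $D$. Let
\[
\phi^\circ(f)=\phi(f)+\frac DN\sum_{uv\in H^\circ}\big(w(u,v)-f(u)-f(v)\big)_+^2 .
\]
Its gradient with respect to $\ip\cdot\cdot$ is
\[
\nabla\phi^\circ(f)(v)=1+2\epsilon f(v)-2D\sum_{u:uv\in H^\circ}\big(w(u,v)-f(u)-f(v)\big)_+ .
\]
Start from $f=0$, and repeat $k$ times the step which replaces $f$ by $f-\nabla\phi^\circ(f)/(6D^2)$ and clips all values to $[0,1]$. The result is $g_H$.

(i) The function $\phi^\circ$ is continuously differentiable and piecewise quadratic, with Hessians between $2\epsilon$ and $2\epsilon+4D^2\le6D^2$. So the step is a contraction in $\|\cdot\|_2$ with factor $1-\epsilon/(3D^2)$. Its fixed point is the minimizer $f^*$ of $\phi^\circ$ on $[0,1]^V$, and $\|g_H-f^*\|_2\le e^{-\epsilon k/(3D^2)}\le3D^2/(\epsilon k)$.

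Since $\phi^\circ(f^*)\le\phi^\circ(f_H)=\phi(f_H)\le1$, the squares of the violations $(w(u,v)-f^*(u)-f^*(v))_+$ on $H^\circ$ sum to at most $N/D$. Increase $f^*$ at each vertex by the largest violation on an incident edge of $H^\circ$, clip at $1$, and set the value to $1$ at all vertices of $H$-degree more than $D$. The resulting function $\tilde f$ covers $H$, and $\zeta=\|\tilde f-f^*\|_2$ satisfies $\E\zeta^2\le2/D+\Delta/D\le3\Delta/D$. On $[0,1]^V$ the function $\phi$ is $3$-Lipschitz, and $\phi(f^*)\le\phi(f_H)$. So (\ref{eq:convex}) gives $\epsilon\|\tilde f-f_H\|_2^2\le3\zeta$. Altogether
\[
\E\|g_H-f_H\|_2\le\frac{3D^2}{\epsilon k}+\Big(\frac{3\Delta}D\Big)^{1/2}+\Big(\frac3\epsilon\Big)^{1/2}\Big(\frac{3\Delta}D\Big)^{1/4}.
\]
Now choose first $D$ and then $k$ polynomially large in $\Delta/\epsilon$.

(ii) The value at $v$ is determined by the part of $(H[U\cup\{v\}])^\circ$ within distance $k$ of $v$. Explore it by a breadth-first search to depth $k$. At each vertex reached, go through its $H$-neighbors until $D+1$ members of $U\cup\{v\}$ have been found or the list is exhausted. In the first case the edges at this vertex are deleted, and the search does not continue from it. At most $\sum_{j\le k}D^j\le(D+1)^k$ vertices are treated, each with at most $D+1$ positive answers.
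\end{proof}

\begin{lemma}\label{lem:est}
There is a number $K=K(\Delta,p,\epsilon)$, with $1\le K\le\exp^{(2)}((\Delta/p)^C)$, for which the following holds. Suppose that the past determines a visible $\Delta$-sparse graph $H$ and a visible family of $(1/\epsilon)$-Lipschitz functions $\chi_v:[0,1]\to[0,1]$. Let $s(v)=\chi_v(f_H(v))$. With one new probe we can construct a visible function $\hat s$ with $\hat s^2\le K$, such that
\[
\bar s(v)=\E[\hat s(v)\mid\mathrm{past}]\quad\text{and}\quad b(v)=\sum_u\big|\mathrm{Cov}(\hat s(u),\hat s(v)\mid\mathrm{past})\big|
\]
satisfy $|\bar s|\le2$, $\E\|\bar s-s\|_1\le\epsilon^3$ and $\E\|b\|_1\le K$.
\end{lemma}

\begin{proof}
Take $D$ and $k$ from Lemma \ref{lem:local}, and apply Lemma \ref{lem:extra} with $Q=(D+1)^{k+1}$ and $\eta=\epsilon^3/2$. Give the vertices independent uniform labels in $[0,1]$, and let $R_q$ be the set of those with label at most $q$. The new probe is $R_p$. Define
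\[
\hat s(v)=\sum_{i=1}^l\alpha_i\,\chi_v\big(g_{H[R_{p_i}\cup\{v\}]}(v)\big).
\]
This function is visible and bounded by $(l/\beta)^l$. Conditionally on the past, Lemma \ref{lem:extra} gives $|\bar s(v)-\chi_v(g_H(v))|\le\epsilon^3/2$ for every $v$. With Lemma \ref{lem:local} (i) this proves the claims about $\bar s$.

Given the past, $\hat s(v)$ depends only on the labels in $B_H(v,k+1)$. Therefore $b(v)\le(l/\beta)^{2l}|B_H(v,2k+2)|$, and by (\ref{eq:balls}) we can take
\[
K=(l/\beta)^{2l}(2k+3)\big((2k+2)\Delta\big)^{2k+2}.
\]
Since $p\le\epsilon$, both $Q$ and $l$ are at most $\exp((\Delta/p)^C)$, which gives the bound on $K$.
\end{proof}

\subsection{Sparsification}

The next lemma uses the random greedy algorithm for independent sets, stopped at an early time. The relation of this algorithm to vertex covers was found by Veldt \cite{Veldt}, and Assadi et al.\ \cite{ABKNS} derive a fractional matching from it. Early stopping makes the matching visible and its entries small.

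\begin{lemma}\label{lem:sparse}
Let $G$ be a visible graph determined by the past, and let $\tau\in(0,p]$. With one new probe we can construct a set $P\subseteq V$, a visible graph $G^-\subseteq G$ and a visible symmetric matrix $A$ with entries in $[0,\tau]$, such that the following holds with $a=A1$.

(i) For every $v$ we have $\E[a(v)\mid\mathrm{past}]=\PP\{v\in P\mid\mathrm{past}\}$ and $\E[a(v)^2\mid\mathrm{past}]\le8$.

(ii) $G^-$ is $(3/\tau)$-sparse and contains every edge of $G$ which has no endpoint in $P$.

(iii) If $S\subseteq V$ is determined by the past, and $Z$ is any random set which meets every edge of $G^-[S]$, then
\[
\E\ip{\one_S}{A\one_S}\le32\sqrt{\E|Z|/N}.
\]
\end{lemma}

\begin{proof}
Give the vertices independent Poisson clocks of rate one. Initially all vertices are alive. When the clock of a living vertex rings, all its living $G$-neighbors die. Let $\sigma_v\in(0,\infty]$ be the time of death of $v$, and define
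\[
P=\{v:\sigma_v\le\tau\},\qquad A(u,v)=\one\{uv\in G\}\min\{\sigma_u,\sigma_v,\tau\}.
\]
With independent uniform variables $\xi_{uv}\in[0,1]$, let $G^-$ consist of the edges $uv\in G$ with $\xi_{uv}\le A(u,v)/\tau$. The probe is the set of vertices whose clock rings by time $\tau$. Only these can cause a death by that time, so $\min\{\sigma_v,\tau\}$ is determined by the clocks and the restriction of $G$ to the probe and $v$. Hence $A$ and $G^-$ are visible.

(i) Condition on the past and fix $v$. While $v$ is alive, it dies at a rate equal to the number of its living neighbors. Let $a_t$ be the integral of this rate over $[0,\min\{t,\sigma_v\}]$, so that $a_\tau=a(v)$, and let $I_t=\one\{\sigma_v\le t\}$. Both $I_t-a_t$ and $2^{-I_t}e^{a_t/2}$ have zero drift and are bounded on $[0,\tau]$, so they are martingales. The first gives the stated identity. The second gives $\E e^{a(v)/2}\le2$, and thus $\E a(v)^2\le8$.

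(ii) An edge without an endpoint in $P$ has $A(u,v)=\tau$, so it belongs to $G^-$. Given $A$, the degree of $v$ in $G^-$ is a sum of independent indicators with total mean $a(v)/\tau$. Therefore
\[
\E\,e^{\tau\deg(v)/3}\le\E(1+\tau/2)^{\deg(v)}\le\E\,e^{a(v)/2}\le2,
\]
and $\E\deg(v)^j\le j!\,(3/\tau)^j$.

(iii) Let $\lambda\ge1$ and $S'=\{v\in S:a(v)\le\lambda\}$. Mark the edges of $G[S']$ with $\xi_{uv}\le A(u,v)/(4\lambda)$. The marked edges which touch no other marked edge form a matching in $G^-[S]$, so there are at most $|Z|$ of them. Given $A$ and the past, an edge $uv\in G[S']$ is one of them with probability at least $A(u,v)/(8\lambda)$, because the expected number of marked edges adjacent to it is at most $1/2$. Thus $\E\ip{\one_{S'}}{A\one_{S'}}\le16\lambda\,\E|Z|/N$. The vertices of $S\setminus S'$ contribute at most $2\ip a{\one\{a>\lambda\}}\le2\|a\|_2^2/\lambda$, so
\[
\E\ip{\one_S}{A\one_S}\le16\lambda\,\E|Z|/N+16/\lambda .
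\]
Take the infimum over $\lambda\ge1$.
\end{proof}

\subsection{Improving a sparse graph}

We come to the main step. A sparse graph is enlarged in such a way that its optimal cover must move, unless its value was already close to $\Gamma$.

\begin{proposition}\label{prop:step}
Let $H$ be visible, $\Delta$-sparse and determined by the past. Let $K=K(\Delta,p,\epsilon)$ and $J=\epsilon^{-6}$. With $3J$ new probes we can construct a visible $(\Delta+3JK/p)$-sparse graph $H'\supseteq H$, such that
\[
\Gamma\le\E\ip{f_H}1+133\,\epsilon+97\,\epsilon^{-3}\rho,\quad\text{where }\rho^2=\E\|f_{H'}-f_H\|_2^2 .
\]
\end{proposition}

\begin{proof}
Write $f=f_H$, $\gamma=\epsilon^4$ and $\tau=p/K$. We construct visible functions $\ell_j$, which on average increase, but hardly exceed $f$. Let
\[
\chi(t)=\min\{1,(1+t/\epsilon)_+\}\quad\text{and}\quad\psi(t)=\int_{-\infty}^t\chi(x)\,dx .
\]
Then
\begin{equation}\label{eq:psi}
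t_+\le\psi(t)\le t_++\epsilon/2\quad\text{and}\quad\psi(t+x)\le\psi(t)+\chi(t)x+x^2/(2\epsilon).
\end{equation}
Start with $\ell_0=0$. For $j=0,\dots,J-1$ carry out the following round.
\begin{enumerate}
\item Apply Lemma \ref{lem:sparse} to $G_j=\{uv:w(u,v)>\ell_j(u)+\ell_j(v)+4\epsilon\}$ to obtain $P_j$, $G_j^-$, $A_j$ and $a_j=A_j1$.
\item Apply Lemma \ref{lem:est} to $H$ and $s_j=\chi(\ell_j-f)$ to obtain $\hat s_j$, $\bar s_j$ and $b_j$.
\item Draw a probe $R^{(j)}$ with inclusion probability $p$, and set
\[
z_j(v)=\frac1p\sum_{u\in R^{(j)}}A_j(v,u)\big(\hat s_j(u)+\epsilon\big),\qquad\ell_{j+1}=\ell_j+\gamma z_j .
\]
\end{enumerate}
By induction all $\ell_j$ and $G_j$ are visible. The graph $H'=H\cup\bigcup_jG_j^-$ is visible and has the stated sparsity. Write $f'=f_{H'}$ and
\[
\Psi_j=\E\ip{\psi(\ell_j-f)}1,\qquad\Lambda_j=\E\ip{\ell_j}1,\qquad\pi_j=\E\ip{a_j}1=\E|P_j|/N .
\]

\emph{Every round gives a cover of all pairs.} A pair outside $G_j$ satisfies its constraint under $\ell_j+2\epsilon$. A pair in $G_j$ either meets $P_j$, or belongs to $G_j^-$ and is covered by $f'$. So $\max\{f',\ell_j+2\epsilon,\one_{P_j}\}$, clipped at $1$, covers all pairs. This function is at most $f+|f'-f|+(\ell_j-f)_++2\epsilon+\one_{P_j}$. Taking expectations gives, for every $j<J$,
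\begin{equation}\label{eq:cover}
\Gamma\le\E\ip f1+\rho+2\epsilon+\Psi_j+\pi_j .
\end{equation}
It remains to find a round for which $\Psi_j+\pi_j$ is small.

\emph{The quadratic form of $s_j$ is small.} Let $S=\{s_j>0\}=\{f<\ell_j+\epsilon\}$. For $uv\in G_j^-[S]$ we have
\[
f'(u)+f'(v)\ge w(u,v)>\ell_j(u)+\ell_j(v)+4\epsilon>f(u)+f(v)+2\epsilon .
\]
So $Z=\{f'>f+\epsilon\}$ meets every such edge. Since $\E|Z|/N\le\rho^2/\epsilon^2$ and $0\le s_j\le\one_S$, Lemma \ref{lem:sparse} (iii) gives
\begin{equation}\label{eq:quad}
\E\ip{s_j}{A_js_j}\le32\rho/\epsilon .
\end{equation}

\emph{The update has small bias and bounded variance.} Let $\E'$ denote expectation given $A_j$ and everything before round $j$. Under this conditioning $\hat s_j$ and $R^{(j)}$ are independent, and $\E'z_j=A_j(\bar s_j+\epsilon)$. The functions $s_j$, $\bar s_j$ and $b_j$ depend only on $H$ and $\ell_j$. They are therefore determined before round $j$, at which time $a_j(v)$ has conditional mean at most one. So for $y=s_j$ and for $y=1$
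\begin{equation}\label{eq:bias}
\big|\E\ip y{z_j}-\E\ip y{A_j(s_j+\epsilon)}\big|\le\E\ip{a_j}{|\bar s_j-s_j|}\le\epsilon^3 .
\end{equation}
With $\mathrm{Cov}'$ denoting the covariance under $\E'$,
\begin{align*}
\E'z_j(v)^2={}&\big(A_j(\bar s_j+\epsilon)\big)(v)^2+\sum_{u,u'}A_j(v,u)A_j(v,u')\,\mathrm{Cov}'(\hat s_j(u),\hat s_j(u'))\\
&+\frac{1-p}p\sum_uA_j(v,u)^2\,\E'(\hat s_j(u)+\epsilon)^2 .
\end{align*}
Bound one factor $A_j$ in each of the two sums by $\tau$ and average over $v$. This gives
\begin{equation}\label{eq:var}
\E\|z_j\|_2^2\le9\,\E\|a_j\|_2^2+\tau\,\E\ip{a_j}{b_j}+\frac{4K\tau}p\,\E\|a_j\|_1\le72+1+4<80 .
\end{equation}
The small entries of $A_j$ have thus removed the dependence on $K$.

\emph{Summation over the rounds.} By symmetry of $A_j$ we can put $x_j=\E\ip{s_j}{A_j1}=\E\ip1{A_js_j}$. From (\ref{eq:psi}), (\ref{eq:quad}), (\ref{eq:bias}) and (\ref{eq:var}) we get
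\begin{align*}
\Psi_{j+1}-\Psi_j&\le\gamma\big(32\rho/\epsilon+\epsilon x_j+\epsilon^3+40\gamma/\epsilon\big),\\
\Lambda_{j+1}-\Lambda_j&\ge\gamma\big(x_j+\epsilon\pi_j-\epsilon^3\big).
\end{align*}
Subtracting $\epsilon$ times the second inequality from the first eliminates $x_j$:
\[
(\Psi_{j+1}-\epsilon\Lambda_{j+1})-(\Psi_j-\epsilon\Lambda_j)\le\gamma\big(32\rho/\epsilon+42\epsilon^3-\epsilon^2\pi_j\big).
\]
By (\ref{eq:psi}) we have $\Psi_0\le\epsilon/2$ and $\Lambda_j\le1+\Psi_j$. Also $\Lambda_0=0$, $\gamma\epsilon^2=1/J$ and $\gamma J=\epsilon^{-2}$. Summation therefore shows, for all $j\le J$, that
\[
(1-\epsilon)\Psi_j+\frac1J\sum_{i<j}\pi_i\le\frac32\epsilon+42\epsilon+32\epsilon^{-3}\rho=:\theta .
\]
Hence $\Psi_j\le2\theta$ for all $j$, and $\pi_j\le\theta$ for some $j<J$. For this $j$ the conclusion follows from (\ref{eq:cover}).
\end{proof}

\subsection{Proof of Theorem \ref{thm:graph}}\label{sec:graphproof}

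It suffices to obtain the error $235\epsilon$ when $1/\epsilon\ge2$ is an integer. Let $T=\epsilon^{-9}$ and $p=\delta\epsilon^{15}/4$. Start with the empty graph $H_0$ and $\Delta_0=1$, and apply Proposition \ref{prop:step} $T$ times. This gives visible graphs $H_0\subseteq\dots\subseteq H_T$, where $H_t$ is $\Delta_t$-sparse and
\[
\Delta_{t+1}=\Delta_t+3\epsilon^{-6}K(\Delta_t,p,\epsilon)/p .
\]
Write $f_t=f_{H_t}$. Since $f_{t+1}$ covers $H_t$, (\ref{eq:convex}) and (\ref{eq:upper}) show that $\phi(f_t)$ increases and that $\epsilon\sum_{t<T}\|f_{t+1}-f_t\|_2^2\le1$. So there is $t<T$ with $\E\|f_{t+1}-f_t\|_2^2\le\epsilon^8$. For this $t$ Proposition \ref{prop:step} gives
\[
\Gamma\le\E\ip{f_t}1+230\epsilon\le\E\phi(f_T)+230\epsilon\le\E\ip{f_T}1+231\epsilon .
\]
On the other hand $\ip{f_T}1\le\Gamma+\epsilon$ always. Thus $\E|\ip{f_T}1-\Gamma|\le233\epsilon$.

Now apply Lemma \ref{lem:est} to $H_T$ and $s=f_T$, with $K=K(\Delta_T,p,\epsilon)$. Draw a last probe $R'$ with inclusion probability $p$, and let
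\[
\hat\Gamma=\frac1{pN}\sum_{v\in R'}\hat s(v).
\]
Given everything before the last two probes, $\hat\Gamma$ has mean $\ip{\bar s}1$ and variance at most $\|b\|_1/N+K/(pN)$. It follows that
\[
\E|\hat\Gamma-\Gamma|\le233\epsilon+\epsilon^3+\sqrt{2K/(pN)},
\]
which is at most $235\epsilon$ if $N\ge\Delta_{T+1}$.

The numbers $y_t=\Delta_t/p$ satisfy $y_{t+1}\le\exp^{(2)}(y_t^C)$, and hence $y_{t+1}\le\exp^{(3)}(\max\{y_t,C\})$. Since $y_0=4\epsilon^{-15}/\delta$, we get $\Delta_{T+1}\le n_0(\epsilon,1/\delta)$.

We have used $3\epsilon^{-15}+2\le4\epsilon^{-15}$ independent probes. Their union $R$ contains the vertices independently with a probability at most $\delta$, and by adding unused vertices we can make it equal to $\delta$. By visibility $\hat\Gamma$ is a function of the random inputs and $w|_R$. The conditional law of the inputs given $R$ does not involve $w$. So $F(R,w|_R)=\E[\hat\Gamma\mid R]$ has the required form, and by Jensen's inequality its error is no larger. \qed

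\subsection{The Wasserstein distance and the missing mass}\label{sec:iid}

The following lemma is a simple case of the principle that an empirical transport cost converges at the speed set by the simpler of the two measures \cite{HSM}.

\begin{lemma}\label{lem:semi}
Let $1/\epsilon$ be an integer, $q=\epsilon^{-3}$, and let $\alpha=\sum_{i=1}^m\alpha_i\delta_{x_i}$ be a probability measure. Then $\E|W(\alpha,\hat\nu_{qm})-W(\alpha,\nu)|\le4\epsilon$.
\end{lemma}

\begin{proof}
The cost becomes continuous if $y$ is replaced by the vector $(d(x_i,y))_{i\in[m]}$. So Kantorovich duality \cite[Theorem 5.10]{Villani} gives, for every $\nu$,
\[
W(\alpha,\nu)=\sup_{g\in\mathbb R^m}\Big(\sum_i\alpha_ig_i+\int\min_i\big(d(x_i,y)-g_i\big)\,\nu(dy)\Big).
\]
After adding a constant we have $\max_ig_i=1$. Raising the negative coordinates to $0$ then leaves the minimum unchanged, so we can restrict $g$ to $[0,1]^m$. The integrand has values in $[-1,1]$ and changes by at most $\epsilon$, if $g$ is rounded to multiples of $\epsilon$. The maximal inequality for sub-Gaussian variables \cite[Section 2.5]{BLM} bounds the expected difference by
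\[
2\epsilon+\sqrt{\frac{2(m\ln(1+1/\epsilon)+\ln2)}{qm}}\le4\epsilon .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with (ii). It suffices to obtain the error $9\epsilon$ when $1/\epsilon$ is an integer. Let $\bar W=\E W(\hat\mu_m,\nu)$. Changing one observation changes $W(\hat\mu_m,\nu)$ by at most $1/m$, so the Efron-Stein inequality gives
\begin{equation}\label{eq:conc}
\E|W(\hat\mu_m,\nu)-\bar W|\le m^{-1/2}\le\epsilon .
\end{equation}

Let $q=\epsilon^{-3}$, and consider auxiliary independent variables $X_1',\dots,X_m'\sim\mu$ and $Y_1',\dots,Y_{qm}'\sim\nu$. Let $V$ have $q$ vertices for each $X_i'$ and one for each $Y_j'$, so that $N=2qm$. A vertex of $X_i'$ and the vertex of $Y_j'$ are joined with weight $1-d(X_i',Y_j')$. All other weights are zero. The maximal weight is attained by a perfect matching between the two sides. By the theorems of Egerv\'ary and Birkhoff, $1-2\Gamma(w)$ is therefore the transport cost between the empirical measures of the two auxiliary samples. Lemma \ref{lem:semi} and (\ref{eq:conc}) give $\E|1-2\Gamma(w)-\bar W|\le5\epsilon$.

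Apply Theorem \ref{thm:graph}, conditionally on the auxiliary samples, with $\delta=\epsilon n/N\ge\epsilon^4/(2L)$. This is allowed, because $N\ge n\ge n_0(\epsilon,L)$. Let $\hat W$ be $1-2F(R,w|_R)$, clipped to $[0,1]$, if $|R|\le n$, and let $\hat W=0$ otherwise. Since $\PP\{|R|>n\}\le\epsilon$, we have $\E|\hat W-\bar W|\le8\epsilon$.

For fixed $R$ the variable $\hat W$ involves at most $n$ of the $X_i'$ and at most $n$ of the $Y_j'$. Substitute $X_1,X_2,\dots$ and $Y_1,Y_2,\dots$ for these. This does not change the law of $\hat W$, and makes it a function of $R$ and $d(\X,\Y)$. Its average over $R$ is a function $F_2$ with $\E|F_2(d(\X,\Y))-\bar W|\le8\epsilon$. Together with (\ref{eq:conc}) this proves (ii).

For (i) take $\nu=\mu$, and split $\X$ into two samples of size $\lfloor n/2\rfloor$. Part (ii), with $3L$ in place of $L$, gives an estimate of $\bar W$, and (\ref{eq:conc}) completes the proof.
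\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mm}]
Again we may assume that $1/\epsilon$ is an integer and prove the error $C\epsilon$. Changing $X_i$ changes $\hat M_{m,\kappa}$ by at most $\kappa/m$, because $i$ can be added to the maximizing set $I$. So $\E|\hat M_{m,\kappa}-\E\hat M_{m,\kappa}|\le\kappa/\sqrt m\le\epsilon$.

Let $q=\epsilon^{-2}$, and draw both auxiliary samples of the previous proof from $\mu$. Take $\kappa q$ vertices for each $X_i'$ and one for each $Y_j'$, joined with weight $\one\{d(X_i',Y_j')\le r\}$. Then $N=(\kappa+1)qm$. By the deficiency form of Hall's theorem, the fraction of the $Y_j'$ left out by a maximum matching is
\[
1-(\kappa+1)\Gamma(w)=\max_{I\subseteq[m]}\Big(\frac1{qm}\Big|\Big\{j:Y_j'\notin\bigcup_{i\notin I}B(X_i',r)\Big\}\Big|-\frac{\kappa|I|}m\Big).
\]
Replacing these $2^m$ relative frequencies by their conditional expectations given the $X_i'$ causes an expected error of at most $\sqrt{(m+1)\ln2/(2qm)}\le\epsilon$. The result is distributed as $\hat M_{m,\kappa}$. Now apply Theorem \ref{thm:graph} with accuracy $\epsilon/(\kappa+1)$ and $\delta=\epsilon n/N$. If $|R|\le n$, the estimate involves at most $n$ auxiliary variables, all of law $\mu$. We clip, substitute the observations and average over $R$ as before.
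\end{proof}

\subsection{The negative results}\label{sec:neg}

\begin{proof}[Proof of Proposition \ref{prop:neg}]
(i) We use the method of matching moments \cite{LNS}. Divide $[n]$ into $n/2$ pairs, and give the points of pair $i$ the masses $(1\pm t_i)/n$, where $t_i\in[-1,1]$. For the discrete metric $W(\hat\mu_n,\mu)=\sum_x(\mu\{x\}-\hat\mu_n\{x\})_+$. If $Z$ is Poisson with mean $\lambda$, then $\E(\lambda-Z)_+$ equals $\lambda e^{-\lambda}$ for $\lambda\in[0,1]$ and $\lambda^2e^{-\lambda}$ for $\lambda\in[1,2]$. Poisson approximation of the binomial therefore gives
\[
\E W(\hat\mu_n,\mu)=\frac1n\sum_{i=1}^{n/2}u(t_i)+O(1/n),\qquad u(t)=(1+|t|)^2e^{-1-|t|}+(1-|t|)e^{-1+|t|}.
\]
The function $u(t)-|t|/e$ is twice continuously differentiable. By Jackson's theorem its uniform distance on $[-1,1]$ from the polynomials of degree at most $k$ is $O(k^{-2})$, while by Bernstein's theorem that of $|t|$ is at least $c/k$ (see \cite{DL}). Take $k=\lceil\ln n\rceil$. For large $n$ the Hahn-Banach theorem gives two probability measures on $[-1,1]$ with the same moments up to order $k$, under which the means of $u$ differ by at least $c/k$.

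Draw the $t_i$ independently from one of these measures. Then $W(\hat\mu_n,\mu)$ deviates from half the corresponding mean of $u$ by $O(n^{-1/2})$ in expectation. The numbers of observations in the pairs are independent of the $t_i$. If none of them exceeds $k$, the likelihood has degree at most $k$ in each $t_i$, so the conditional law of the sample is the same for both measures. The remaining event has probability at most $n2^k/k!$, which tends to zero. Hence every estimator has an expected error of at least $c/k$ under one of the two measures.

(ii) Let $q\ge2n/\epsilon$ be prime and $\mathcal X=\mathbb F_q^2$. Let $\mathcal F$ consist of the functions $\one_S-\one_{S'}$, where $S$ is a subset of the graph of a polynomial of degree less than $n$, and $|S'|\le n$. Let $\mu$ be uniform on the graph of a polynomial $g$.

If $\deg g<n$, take for $S'$ the observed points and for $S$ the rest of the graph. This shows that the supremum is at least $2-2n/q$. If $g$ is monic of degree $n$, every admissible $S$ meets its graph in at most $n$ points. Then $|\int f\,d\mu|\le n/q$ for all $f\in\mathcal F$, and the supremum is at most $1+n/q$. If $g$ is drawn uniformly from either family, its values at any $n$ distinct arguments are independent and uniform. The sample thus has the same law in both cases, and in one of them the expected error is at least $(1-3n/q)/2\ge1/2-\epsilon$.
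\end{proof}

\end{document}
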